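# Near-critical reflection of internal waves at finite amplitude

Claude

*Autonomous unpublished manuscript*

## Abstract

We analyse the two-dimensional reflection of an internal gravity wave from a nearly critical slope in an inviscid, uniformly stratified fluid. A wave of amplitude $a$, whose frequency is within $O(\delta)$ of critical, drives a layer of thickness $\delta$ in which the along-slope displacement is of order $\varepsilon=a/\delta$. Dauxois & Young (1999) treated the limit $\delta=\varepsilon^2\to0$ by a formal expansion and obtained a linear amplitude equation.

For a dense class of incident envelopes, we construct exact solutions of the nonlinear Boussinesq equations for every $\varepsilon$ below a threshold that is independent of $\delta$. The admissible amplitude is thus raised from $\delta^{3/2}$ to $\delta$. The solutions last throughout the slow time $1/\delta$ and can carry shear of order $1/\delta$. They prove the inviscid approximation of Dauxois & Young, including the predicted overturning time.

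As $\delta\to0$ with $\varepsilon$ fixed, the solutions converge to the solution of a new, fully nonlinear amplitude equation. The known cancellation of resonant terms is the first instance of an exact identity. At finite amplitude a nonlinear correction survives, and we find it explicitly.

## 1. Introduction

### 1.1 Internal waves at a critical slope

Internal waves that meet sloping topography are thought to supply much of the energy for mixing near the ocean floor. Reflection preserves the frequency of a wave, and therefore the inclination of its rays. When the bottom has the same inclination as the rays, the steady linear solution of Phillips (1966) has a reflected wave of unbounded amplitude and wavenumber. Enhanced energy is indeed observed near the critical frequency (Eriksen 1998).

Dauxois & Young (1999), hereafter DY, resolved the singularity with a matched asymptotic expansion. They found a thin, slowly evolving layer which radiates a second harmonic and overturns. The resonant nonlinear terms cancelled at the order they considered, so that their amplitude equation is linear.

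### 1.2 Experiments and earlier theory

Laboratory experiments show the overturning (Dauxois, Didier & Falcon 2004) and the harmonics (Peacock & Tabaei 2005; Gostiaux *et al.* 2006). Scotti (2011) gave a time-dependent linear inviscid solution that is valid through the critical angle. Kataoka & Akylas (2020) developed a weakly nonlinear viscous model for beams. Akylas (2010) reported a fully nonlinear evolution for *oblique* incidence, where there is a mean flow along the isobaths.

The closest rigorous work is that of Bianchini, Dalibard & Saint-Raymond (2021). They constructed an approximate wave-packet solution with viscosity and diffusivity of order $\delta^3$. In our notation their $L^2$ error bound is $\varepsilon\delta\exp\{(1+\varepsilon/\delta)t\}$, where $\varepsilon/\delta$ is the size of the shear. This is useful for shear of order one and for times that are at most logarithmic in $\delta$. Bianchini & Paul (2024) treated beams, with better accuracy and a longer time of validity.

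Energy estimates of this kind allow errors to grow like the exponential of the integrated shear. Over the slow time, and at the amplitude used by DY, that factor is $\exp(C\varepsilon^{-3})$. To our knowledge, no solution of the full equations has been shown to follow the DY evolution in their regime.

### 1.3 Questions and strategy

We ask whether the Boussinesq equations have such solutions, and what replaces the linear amplitude equation for stronger waves. Theorems 1 and 2 answer these questions for an inviscid fluid.

Several of our tools are borrowed. The coordinates are semi-Lagrangian, as in the long-wave theory of Zakharov (1980). Particles in the layer oscillate harmonically at any amplitude, as in a cold plasma (Dawson 1959; Davidson & Schram 1968). Expansion in growing exponentials is Lyapunov's method for unstable manifolds, used in fluid mechanics by Grenier (2000). Norms based on absolutely summable Fourier coefficients were used for vortex sheets by Duchon & Robert (1988). The new ingredients are the identity (2.14) and estimates that are uniform in $\delta$.

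The problem is formulated in §2. In §3 we construct the exact solution and discuss overturning. The amplitude equation is derived in §4. Section 5 is a formal remark on viscosity, and §6 contains the conclusions. Two estimates are proved in the appendices.

## 2. Analysis

### 2.1 Formulation in coordinates attached to the slope

The slope has inclination $0<\gamma<\pi/2$, and we write $s=\sin\gamma$, $c=\cos\gamma$. The coordinate $x$ runs along the slope and $z$ is normal to it. In units in which the buoyancy frequency and the along-slope wavenumber are one,

$$
\frac{Du}{Dt}+p_x=sb,\qquad \frac{Dw}{Dt}+p_z=cb,\qquad \frac{Db}{Dt}+su+cw=0,\qquad u_x+w_z=0, \tag{2.1}
$$

with $w=0$ at $z=0$. All fields are $2\pi$-periodic in $x$.

Let $(\eta,h)$ be the displacement of a particle from its rest position. We keep $x$ as a coordinate, but replace $z$ by the material label $\zeta=z-h$. Suppose that functions $\eta,h,P$ of $(x,\zeta,t)$ satisfy

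$$
\eta_x+h_\zeta=0,\qquad h|_{\zeta=0}=0,\qquad J\equiv1-\eta_x>0, \tag{2.2}
$$

and put

$$
u=\eta_t/J,\qquad D=\partial_t+u\partial_x,\qquad w=Dh,\qquad b=-(s\eta+ch),\qquad p=P. \tag{2.3}
$$

The change of coordinates is invertible because $z_\zeta=J$. Since $Dx=u$ and $Dz=w$, the operator $D$ is the material derivative. The buoyancy equation follows from $D\eta=u$. The divergence of the velocity is $u_x+DJ/J$, which vanishes because

$$
J_t+(uJ)_x=0. \tag{2.4}
$$

Write $\Pi=P_x$ and $G=D^2h+c(s\eta+ch)$. Using $P_\zeta=Jp_z$ and $\Pi=p_x+h_xp_z$, the momentum equations become

$$
(D^2+s^2)\eta=Q\equiv-(\Pi+sch+h_xG),\qquad P_\zeta+JG=0. \tag{2.5}
$$

With the nonlinear terms on the right, these are

$$
\begin{aligned}
\eta_{tt}+s^2\eta+sch+\Pi&=f\equiv(\partial_t^2-D^2)\eta-h_xG,\\
h_{tt}+c^2h+sc\eta+P_\zeta&=g\equiv(\partial_t^2-D^2)h+\eta_xG .
\end{aligned} \tag{2.6}
$$

No approximation has been made. The advantage of these coordinates is that $f$ and $g$ contain no derivative across the layer.

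### 2.2 Incoming and outgoing waves

Let $\theta=x-st$ be the phase of an exactly critical wave. Consider a mode proportional to $e^{ik\theta+\lambda t}$, with $k\ge1$ and $\operatorname{Re}\lambda>0$. Its complex frequency is

$$
\omega=sk+i\lambda=\sin\beta,\qquad |\operatorname{Re}\beta|<\pi/2,\quad \operatorname{Im}\beta>0 .
$$

Define

$$
\mu_\pm=ik\cot(\gamma\pm\beta),\qquad Y_\pm=\sin\beta\cos\beta\;h\mp\Pi .
$$

Then $\operatorname{Re}\mu_+>0>\operatorname{Re}\mu_-$, so $Y_+$ is the incoming wave and $Y_-$ is the outgoing wave. We use the identities

$$
\begin{gathered}
s^2-\omega^2=\sin(\gamma+\beta)\sin(\gamma-\beta),\qquad c^2-\omega^2=\cos(\gamma+\beta)\cos(\gamma-\beta),\\
sc\mp\sin\beta\cos\beta=\cos(\gamma\pm\beta)\sin(\gamma\mp\beta).
\end{gathered}
$$

They reduce (2.2) and (2.6) to $\partial_\zeta Y_\pm=\mu_\pm Y_\pm\pm(\mu_\pm f-ikg)$, with $Y_++Y_-=0$ at the wall. In a strip $0\le\zeta\le L$ the solution is

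$$
\begin{aligned}
Y_+&=Y_+(L)e^{\mu_+(\zeta-L)}+\int_\zeta^Le^{\mu_+(\zeta-\zeta')}(ikg-\mu_+f)\,d\zeta',\\
Y_-&=-Y_+(0)e^{\mu_-\zeta}+\int_0^\zeta e^{\mu_-(\zeta-\zeta')}(ikg-\mu_-f)\,d\zeta',
\end{aligned} \tag{2.7}
$$

$$
h=\frac{Y_++Y_-}{\sin2\beta},\qquad \Pi=\frac{Y_--Y_+}{2},\qquad \eta=\frac{f}{s^2-\omega^2}+\frac{i(\mu_+Y_++\mu_-Y_-)}{k\sin2\beta}. \tag{2.8}
$$

Modes with $k<0$ follow by conjugation. For $k=0$ we have $h=\Pi=0$ and $\eta=f/(s^2+\lambda^2)$, and the second equation in (2.6) gives the mean pressure.

### 2.3 The incident wave and the near-critical scaling

Introduce a small parameter $\delta$ and put

$$
\xi=\zeta/\delta,\qquad T=c\delta t,\qquad \varepsilon=a/\delta .
$$

We follow the flow from rest at $T=-\infty$ to a final time, which we call $T=0$. The incident wave has normal displacement of amplitude $aA(T)$, where the envelope is any finite sum

$$
A(T)=\sum_jA_je^{\sigma_jT},\qquad \sigma_0\equiv\min_j\operatorname{Re}\sigma_j>0. \tag{2.9}
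$$

Weierstrass's theorem, applied in the variable $e^T$, shows that such sums approximate uniformly every continuous envelope on $T\le0$ that vanishes at $-\infty$. A departure from the critical frequency is represented by a factor $e^{i\sigma T}$ with $\sigma$ real.

The *reflection problem* is to solve (2.1) in the material strip $0\le\zeta\le L$, where $1\le L\le1/\delta$, with the incoming wave prescribed at the top:

$$
Y_+(L)=-\tfrac i2\,aA_j\sin2\beta\;e^{\mu_+L}\quad\text{for }(k,\lambda)=(1,c\delta\sigma_j), \tag{2.10}
$$

and $Y_+(L)=0$ for all other modes with $k\ge1$. Harmonics therefore leave the strip freely.

The linear solution, obtained with $f=g=0$, has

$$
\begin{aligned}
h^0&=a\operatorname{Im}\sum_jA_j(e^{\mu_+\zeta}-e^{\mu_-\zeta})e^{i\theta+\sigma_jT},\\
\eta^0&=a\operatorname{Re}\sum_jA_j(\mu_+e^{\mu_+\zeta}-\mu_-e^{\mu_-\zeta})e^{i\theta+\sigma_jT}.
\end{aligned} \tag{2.11}
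$$

For these modes $\beta-\gamma=i\delta\sigma_j+O(\delta^2)$. Hence $\mu_+=i\cot2\gamma+O(\delta)$ and $\delta\mu_-=-1/\sigma_j+O(\delta)$. It follows that

$$
\eta^0=\varepsilon\operatorname{Re}(S_\xi e^{i\theta})+O(\varepsilon\delta),\qquad S=\sum_jA_je^{\sigma_jT}(1-e^{-\xi/\sigma_j}), \tag{2.12}
$$

uniformly in the strip. This relation may be differentiated with respect to $x$, $t$ and $\xi$. The function $S$ satisfies

$$
S_{\xi T}+S=A,\qquad S(0,T)=0. \tag{2.13}
$$

Apart from conjugation and a phase factor, this is the inviscid amplitude equation of DY. When $\delta=\varepsilon^2$, our $\varepsilon$, $\xi$ and $T$ agree at leading order with their $\varepsilon$, $\xi$ and $t_2$. We impose no relation between $\varepsilon$ and $\delta$.

### 2.4 Cancellation of the resonant terms

For $k=1$ and small $\lambda$, the divisor $s^2-\omega^2$ in (2.8) is of order $\lambda$, which can be as small as $\delta$. We must show that $f$ is correspondingly small. Put

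$$
q=u-is\eta,\qquad m=Je^{i\eta},\qquad M=(D^2+s^2)\eta=(D+is)q .
$$

By (2.4), $(qm)_t+(uqm)_x=JD(qe^{i\eta})=m(Dq+iuq)$. Therefore

$$
Mm=(\partial_t+is)(qm)+(\partial_x-i)(uqm). \tag{2.14}
$$

Let $[\,\cdot\,]_{k\lambda}$ denote the coefficient of $e^{ik\theta+\lambda t}$. On a mode with $k=1$, the operator $\partial_t+is$ is multiplication by $\lambda$, and $\partial_x-i$ vanishes. Thus $[Mm]_{1\lambda}=\lambda[qm]_{1\lambda}$. Similarly $[\eta_{tt}+s^2\eta]_{1\lambda}=\lambda[\eta_t-is\eta]_{1\lambda}$. Substitution in the definition of $f$ gives

$$
[f]_{1\lambda}=\lambda[\eta_t-is\eta-qm]_{1\lambda}+[M(m-1)-h_xG]_{1\lambda}. \tag{2.15}
$$

The first term carries the factor $\lambda$. On a solution $M=Q$, so the second term carries a factor $h$, $h_x$ or $\Pi$, and these will be of order $\delta$. The cancellation found by DY therefore holds at every order in the amplitude.

## 3. An exact solution

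### 3.1 Series and norms

From here on, $C$ denotes positive constants that depend only on $\gamma$ and $A$. Let $\kappa=\max_j|\sigma_j|/\operatorname{Re}\sigma_j$. The set

$$
\Sigma=\{\lambda:\ \operatorname{Re}\lambda\ge c\sigma_0\delta,\ \ |\lambda|\le\kappa\operatorname{Re}\lambda\}
$$

contains the incident exponents and is closed under addition and conjugation. We work with countable series

$$
v=\sum_{k\in\mathbb Z,\ \lambda\in\Sigma}v_{k\lambda}(\zeta)e^{ik\theta+\lambda t},\qquad t\le0,
$$

with $C^1$ coefficients. Products are convolutions of coefficients. Identities such as (2.14), which use only the product rule, hold coefficient by coefficient.

Write $n=1+|k|+|\lambda|$. For $\lambda\in\Sigma$ we have $|\lambda|\le\kappa\operatorname{Im}\omega$, and hence

$$
n/C\le|\omega|\le n\qquad(k\neq0). \tag{3.1}
$$

Short along-slope waves therefore have high frequency and cannot resonate with free internal waves.

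For a positive weight $V(\zeta)$ and $r\ge1$, define

$$
|v_{k\lambda}|_V=\sup_\zeta\frac{|v_{k\lambda}|+\delta|\partial_\zeta v_{k\lambda}|/n}{V},\qquad \|v\|_{r,V}=\sum_{k,\lambda}\Big(1+\frac{|\lambda|}{\delta}\Big)n^r|v_{k\lambda}|_V .
$$

These norms are complete. Both $n$ and $1+|\lambda|/\delta$ are submultiplicative under addition of indices, so

$$
\|v\tilde v\|_{r,V\tilde V}\le\|v\|_{r,V}\|\tilde v\|_{r,\tilde V}. \tag{3.2}
$$

A derivative in $x$ or $t$ lowers $r$ by one. The weight that describes the layer is

$$
W=\frac{\delta}{\delta+\min(\zeta,1)},\qquad \tfrac12\delta\le W\le1 .
$$

We measure a real triple $U=(\eta,h,\Pi)$ by

$$
N(U)=\|\eta\|_{4,W}+\|h\|_{4,W}+\|h\|_{3,\delta}+\|\Pi\|_{1,\delta}.
$$

For the linear solution (2.11), $|e^{\mu_+\zeta}|\le C$ because $\delta L\le1$, and $\delta|\mu_-e^{\mu_-\zeta}|\le CW$. With (2.8) this gives $N(U^0)\le C\varepsilon$.

### 3.2 The linear response

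Fix a small $\lambda_0>0$ that depends only on $\gamma$ and $\kappa$. A mode is called *resonant* if $|k|=1$ and $|\lambda|\le\lambda_0$. The following estimate is proved in Appendix A.

**Lemma.** *Consider one mode with $\lambda\in\Sigma$ and $Y_+(L)=0$. Suppose that $|g|_{W^2}\le1$ and $|f|_V\le1$, where $V=|\lambda|W^2+\delta W$ for a resonant mode and $V=W^2$ otherwise. Then, uniformly in $k$, $\lambda$, $\delta\le1$ and $L\le\infty$,*

$$
n^2|\eta|_W+n^2|h|_W+n|h|_\delta+n^{-1}|\Pi|_\delta\le C. \tag{3.3}
$$

### 3.3 The nonlinear problem

Given $U$ with $N(U)$ small, compute $f$ and $g$ from their definitions in (2.6). On the resonant modes with $k=1$, replace $f$ by the expression obtained from (2.15) on writing $Q$ for $M$:

$$
[\tilde f]_{1\lambda}=\lambda[\eta_t-is\eta-qm]_{1\lambda}+[Q(m-1)-h_xG]_{1\lambda}. \tag{3.4}
$$

Use the conjugate expression for $k=-1$, and put $\tilde f=f$ on all other modes. Let $\mathcal F(U)$ be the solution of the linear problem with forcing $(\tilde f,g)$ and $Y_+(L)=0$.

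The quantities $f$, $g$ and $\eta_t-is\eta-qm$ are power series in $\eta$, $h$ and their $(x,t)$-derivatives of order at most two. Each series begins with quadratic terms. Also $\|h_x\|_{2,\delta}+\|Q\|_{1,\delta}\le CN(U)$. By (3.2),

$$
\|f\|_{2,W^2}+\|g\|_{2,W^2}+\|\eta_t-is\eta-qm\|_{2,W^2}+\|Q(m-1)-h_xG\|_{1,\delta W}\le CN(U)^2. \tag{3.5}
$$

The same series give Lipschitz constants $CR$ on a small ball $N(U)\le R$. Multiply (3.3) by $n^2(1+|\lambda|/\delta)$ and sum over the modes, noting that $n\le C$ on the resonant ones. On this ball we obtain

$$
N(\mathcal F(U))\le CR^2,\qquad N(\mathcal F(U)-\mathcal F(U'))\le CR\,N(U-U').
$$

These constants do not depend on $\delta$. For $\varepsilon\le\varepsilon_0$, the map $U\mapsto U^0+\mathcal F(U)$ is therefore a contraction on a ball of radius $C\varepsilon$. Its fixed point satisfies

$$
N(U)\le C\varepsilon,\qquad N(U-U^0)\le C\varepsilon^2. \tag{3.6}
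$$

It remains to undo the replacement of $M$ by $Q$. The residual

$$
E=M-Q=\eta_{tt}+s^2\eta+sch+\Pi-f
$$

equals $\tilde f-f$ at the fixed point, so it contains only resonant modes. By (2.15) and (3.4), $[E]_{1\lambda}=-[E(m-1)]_{1\lambda}$ on those modes. Hence $\|E\|_{1,1}\le C\varepsilon\|E\|_{1,1}$. For small $\varepsilon_0$ this forces $E=0$, and $U$ solves (2.6).

The bounds (3.6) show that $J>0$ and that the fields (2.3) are continuously differentiable. They also show that $|h|+|w|\le C\varepsilon\delta$. Thus $z/\delta=\xi+O(\varepsilon)$ and $\delta\partial_z=J^{-1}\partial_\xi$. Combining (2.3), (2.12) and (3.6), we have proved the following.

**Theorem 1.** *Let $0<\gamma<\pi/2$ and let $A$ have the form (2.9). There are positive constants $\varepsilon_0$, $\delta_0$ and $C$ with the following property. For all $\varepsilon\le\varepsilon_0$, $\delta\le\delta_0$ and $1\le L\le1/\delta$, the reflection problem has a classical solution on $-\infty<t\le0$ that tends to rest as $t\to-\infty$. With $S$ evaluated at $(z/\delta,T)$,*

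$$
\big|u+ib+i\varepsilon sS_\xi e^{i\theta}\big|+\big|\delta\partial_z(u+ib)+i\varepsilon sS_{\xi\xi}e^{i\theta}\big|+|w|\le C\varepsilon(\varepsilon+\delta) \tag{3.7}
$$

*at every point and time.*

The regime of DY is the case $\delta=\varepsilon^2$. There the velocity, the buoyancy and the shear are all predicted with relative error $O(\varepsilon)$.

The open boundary can be replaced by a wavemaker in the half-plane. Apply a body force $\Gamma\nabla\zeta$, where

$$
\Gamma=-a\sin2\gamma\;\chi(\zeta)\operatorname{Re}\big[Ae^{i(\theta+\zeta\cot2\gamma)}\big]
$$

and $\chi$ is a smooth bump of unit integral supported in $1<\zeta<2$. This only adds $\Gamma$ to $g$. In (2.7), with $L=\infty$, the new integrals are $O(a)$ in $Y_+$ and $O(a\delta)$ in $Y_-$. For $\zeta\le1$ the linear response is (2.11), with each $A_j$ multiplied by $1+O(\delta)$. Hence (2.12) and the bound $N(U^0)\le C\varepsilon$ still hold, and so does Theorem 1.

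### 3.4 Overturning

The vertical gradient of the total buoyancy is $1+sb_x+cb_z$, and $b_x=O(\varepsilon)$. By (3.7),

$$
\min_{x,z}(1+sb_x+cb_z)=1-\frac{\varepsilon}{\delta}\Big[sc\max_\xi|S_{\xi\xi}|+O(\varepsilon+\delta)\Big]. \tag{3.8}
$$

To compare with a sudden switch-on, write (2.12) as

$$
S_\xi=\int_0^\infty A(T-\tau)J_0(2\sqrt{\xi\tau})\,d\tau ,
$$

where $J_0$ is the Bessel function. The kernel is bounded by $1$, and its $\xi$-derivative is bounded by $\tau$. Thus $S_\xi$ and $S_{\xi\xi}$ depend continuously, in the uniform norm, on $A$ in the norm $\int(1+|T|)|A|\,dT$. In that norm a unit step at $T=-T_1$ is a limit of envelopes (2.9). To see this, smooth the step and approximate $e^{-T}A$ by a polynomial in $e^T$.

For the step, $S$ is the similarity solution of DY:

$$
S=1-J_0\big(2\sqrt{\xi(T+T_1)}\big),\qquad \max_\xi|S_{\xi\xi}|=\tfrac12(T+T_1)^2\qquad(T\ge-T_1).
$$

Take $T_1>(2/sc)^{1/2}$ and $\varepsilon=\delta=a^{1/2}$. The leading part of (3.8) changes sign after the elapsed time

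$$
t_o=\Big(\frac{2}{a\sin\gamma\cos^3\gamma}\Big)^{1/2}. \tag{3.9}
$$

Consequently, *given any tolerance, there is an envelope close to the step such that, for all sufficiently small $a$, the exact solution first overturns at the time (3.9) to within that relative tolerance.* This is the overturning time predicted by DY.

If instead $\delta\ll\varepsilon\ll1$, the gradient (3.8) becomes large and negative. The solution nevertheless remains classical and continues to obey (3.7).

## 4. The inner region at finite amplitude

We now fix $\varepsilon\le\varepsilon_0$ and let $\delta\to0$ with $\delta L\to0$. The fields are regarded as functions of $(\theta,\xi,T)$. Angle brackets denote the mean over $\theta$, and $v_k=\langle ve^{-ik\theta}\rangle$. Put

$$
H=h/\delta,\qquad K=(\Pi-sch)/(sc\delta),\qquad \vartheta=\varepsilon e^{\sigma_0T}.
$$

By (3.6), $|\eta|\le C\vartheta W$ and $|H|+|K|\le C\vartheta$, while $W\to(1+\xi)^{-1}$. The factor $1+|\lambda|/\delta$ in the norm controls derivatives in $T$. Thus $\eta$, $\eta_\theta$, $\eta_{\theta\theta}$, $H$, $H_\theta$ and $K$ have uniformly bounded first derivatives. By the Arzelà–Ascoli theorem they converge, locally uniformly, along a subsequence. We now identify the limit.

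### 4.1 Leading order

In the limit $\partial_t\to-s\partial_\theta$, and so $D\to-sJ^{-1}\partial_\theta=-s\partial_\phi$, where $\phi=\theta-\eta$. Since $Q=O(\delta)$, equation (2.5) becomes $\eta_{\phi\phi}+\eta=0$. Hence

$$
\eta=\operatorname{Re}\big[\mathcal A(\xi,T)e^{i(\theta-\eta)}\big]. \tag{4.1}
$$

This is Kepler's equation, which determines $\eta$ when $|\mathcal A|<1$. Integrating by parts and changing variable to $\phi$ gives $\langle\eta\rangle=0$ and

$$
\eta_k=\frac ik\Big(\frac{-i\mathcal A}{|\mathcal A|}\Big)^kJ_k(k|\mathcal A|)\qquad(k\ge1). \tag{4.2}
$$

From (2.2),

$$
H=-\int_0^\xi\eta_\theta\,d\xi'. \tag{4.3}
$$

Also $G\to sc\eta$, and the second equation in (2.5) gives

$$
K_\xi=\tfrac12(\eta^2)_{\theta\theta}. \tag{4.4}
$$

### 4.2 Order $\delta$

For $\delta>0$ define $\mathcal A^\delta=(i/s)\langle qme^{-i\theta}\rangle$. In the limit $q=-is\mathcal Ae^{i\phi}$, so $\mathcal A^\delta\to\mathcal A$. The identity (2.14) gives, exactly,

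$$
\mathcal A^\delta_T=\frac{i}{sc\delta}\langle Qme^{-i\theta}\rangle,\qquad -\frac{Q}{sc\delta}=2H+K+\frac{H_\theta G}{sc}.
$$

Passing to the limit, we obtain

$$
\mathcal A_T=-i\big\langle F\,(1-\eta_\theta)\,e^{-i(\theta-\eta)}\big\rangle,\qquad F=2H+\eta H_\theta+K. \tag{4.5}
$$

### 4.3 Matching to the outer region

To close (4.5) we need $K$ at the wall, where $\Pi=-Y_+$. Fix $k\ge1$, set $\zeta=0$ in (2.7), multiply by $e^{\lambda t}/(sc\delta)$ and sum over $\lambda$.

By (3.5), the range $\zeta'>\delta^{1/2}$ contributes $O(\delta^{1/2}+\delta L)$. The exponents with $|\lambda|>\delta^{1/2}$ contribute $O(\delta^{1/2})$. In the remaining terms, uniformly, $e^{-\mu_+\zeta'}\to1$ and $\mu_+\to ik\cot(\gamma+\beta_k)$. Here

$$
\sin\beta_k=ks,\qquad \cos\beta_k=\begin{cases}\sqrt{1-k^2s^2},&ks\le1,\\-i\sqrt{k^2s^2-1},&ks>1.\end{cases}
$$

From (2.6), $f_k\to(s^2-\sin^2\beta_k)\eta_k$ and $g_k\to\tfrac12isck(\eta^2)_k$. Both are dominated by $C(1+\xi)^{-2}$ in the range that remains. Moreover,

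$$
(s^2-\sin^2\beta_k)\cot(\gamma+\beta_k)=-sc\Lambda_k,\qquad \Lambda_k\equiv\frac{\sin2\beta_k}{\sin2\gamma}-1 .
$$

The incident wave (2.10) contributes $i\varepsilon A$ to $K_1$. Dominated convergence now gives $K_k$ at the wall, and (4.4) extends it to all $\xi$:

$$
\begin{aligned}
K_1&=i\varepsilon A+\tfrac12\int_\xi^\infty(\eta^2)_1\,d\xi',\\
K_k&=-ik\Lambda_k\int_0^\infty\eta_k\,d\xi'+\tfrac12k^2\int_\xi^\infty(\eta^2)_k\,d\xi'\qquad(k\ge2).
\end{aligned} \tag{4.6}
$$

The mean of $K$ is zero, and $K_{-k}=K_k^*$. Equations (4.1), (4.3), (4.5) and (4.6) form a closed equation for $\mathcal A$.

By (4.2), $\mathcal A-2\eta_1=O(|\mathcal A|^3)$. The bounds on $\eta$ and $H$ therefore imply

$$
|\mathcal A|\le\tfrac12,\qquad (1+\xi)|\mathcal A|+\Big|\int_0^\xi\mathcal A\,d\xi'\Big|\le C\vartheta. \tag{4.7}
$$

Appendix B shows that there is only one solution in this class. All subsequences thus have the same limit, which proves the following.

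**Theorem 2.** *Fix $\varepsilon\le\varepsilon_0$, and let $\delta\to0$ with $\delta L\to0$. The displacement $\eta$ of the solution in Theorem 1 converges, locally uniformly in $(\theta,\xi,T)$, to the Kepler profile (4.1). Its amplitude $\mathcal A$ is the unique solution of (4.5), with (4.3) and (4.6), that satisfies (4.7).*

### 4.4 The first nonlinear correction

Let $I_1$, $I_2$ and $I_3$ be the integrals of $\mathcal A$, $\mathcal A^2$ and $|\mathcal A|^2\mathcal A$ from $0$ to $\xi$. An overbar denotes the value at $\xi=\infty$. From (4.2),

$$
\eta_1=\tfrac12\mathcal A-\tfrac1{16}|\mathcal A|^2\mathcal A+\cdots,\qquad \eta_2=-\tfrac i4\mathcal A^2+\cdots .
$$

To cubic order, (4.3) and (4.6) give

$$
\begin{aligned}
F_1&=i\big[\varepsilon A-I_1+\tfrac14I_3-\tfrac18\bar I_3-\tfrac12\mathcal A^*I_2-\tfrac18\mathcal A^2I_1^*\big],\\
F_2&=-\tfrac32I_2+\tfrac12(1-\Lambda_2)\bar I_2+\tfrac14\mathcal AI_1 .
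\end{aligned}
$$

Integration by parts turns (4.5) into $\mathcal A_T=-i\sum_kkF_k(e^{i\eta})_{1-k}$. The coefficients of $e^{i\eta}$ with indices $0$, $-1$ and $2$ are $1-\frac14|\mathcal A|^2$, $\frac i2\mathcal A^*$ and $\frac18\mathcal A^2$ to the order needed. Thus

$$
\begin{aligned}
\mathcal A_T+I_1-\varepsilon A={}&\tfrac14I_3-\tfrac18\bar I_3+\tfrac12|\mathcal A|^2I_1-\tfrac14\mathcal A^2I_1^*-2\mathcal A^*I_2\\
&+\tfrac12(1-\Lambda_2)\mathcal A^*\bar I_2-\tfrac14\varepsilon A|\mathcal A|^2+\tfrac18\varepsilon A^*\mathcal A^2+O(\varepsilon^5).
\end{aligned} \tag{4.8}
$$

Setting the left side to zero gives (2.13), with $\mathcal A=\varepsilon S_\xi$. The displacement of the second harmonic at the edge of the layer is $H_2=-\frac12\bar I_2$ at leading order, which agrees with DY.

The energy budget provides a check on the coefficients. When $\bar I_1$ exists, (4.8) gives, through quartic order,

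$$
\frac{d}{dT}\int_0^\infty|\mathcal A|^2d\xi=\varepsilon^2|A|^2-\big|\varepsilon A-\bar I_1+\tfrac18\bar I_3\big|^2-(1+\operatorname{Re}\Lambda_2)|\bar I_2|^2 .
$$

The three terms are the incident flux, the flux carried away by the short reflected wave, and the flux radiated in the second harmonic. The last vanishes for $\gamma\ge30^\circ$, when that harmonic does not propagate.

The cubic terms in (4.8) do not cancel. For example, take $A=e^T$ and put $y=\varepsilon e^T$. By (3.6), $\mathcal A=ye^{-\xi}+O(\varepsilon y/(1+\xi))$, so that $\bar I_2\approx y^2/2$ and $\bar I_3\approx y^3/3$. Integrating (4.8) at the wall, we find

$$
\mathcal A(0,T)=y+\frac{1}{18}\Big(2-\frac{3\cos\beta_2}{\cos\gamma}\Big)y^3+O(\varepsilon^4). \tag{4.9}
$$

For this envelope, nonlinearity weakens the oscillation at the wall if $\sin^2\gamma<5/32$ and strengthens it if $\sin^2\gamma>5/32$. Above $30^\circ$ it also shifts the phase.

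## 5. Viscous effects

This section is formal and is not covered by the theorems. A viscosity $\nu=O(\delta^3)$, without diffusion of buoyancy, adds $\nu u_{zz}$ to $Q$ at leading order. The right side of (4.5) then gains the term

$$
\frac{i\nu}{sc\delta^3}\big\langle e^{-i\phi}(u_\xi/J)_\xi\big\rangle,\qquad u=s\operatorname{Im}(\mathcal Ae^{i\phi}),
$$

and the no-slip condition is $\mathcal A(0,T)=0$. The linear part of this term is $\nu\mathcal A_{\xi\xi}/(2c\delta^3)$, which is the dissipative term of DY at zero diffusivity.

## 6. Conclusion and discussion

The inviscid Boussinesq equations have solutions that describe near-critical reflection throughout the slow time $1/\delta$, for amplitudes up to $a=\varepsilon_0\delta$. When $a\ll\delta$ they obey the linear equation of DY, so the restriction $a\sim\delta^{3/2}$ is unnecessary. When $a\sim\delta$ they obey the nonlinear equation (4.5). Both results rest on the fact that particles in the layer oscillate at the critical frequency whatever their amplitude.

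The results have four limitations. Dissipation is excluded from the proofs. The threshold $\varepsilon_0$ depends on the slope and the envelope, and we have not computed it. A discontinuous switch-on is approximated rather than included. Finally, we make no claim of stability. Even small plane internal waves can be unstable (Bianchini, Franzoi & Maspero 2026), and we expect noise to disrupt a strongly overturned layer. The exact solutions show that overturning alone does not force such a breakdown, and they provide a basic state for a stability analysis.

Equation (4.5) makes sense as long as $|\mathcal A|<1$. At $|\mathcal A|=1$ the profile (4.1) develops an infinite along-slope gradient. Whether a strong enough incident wave drives the layer to this front remains open.

## Appendix A. Proof of the lemma

We use three inequalities, valid for any $\rho>0$. Write $\mathcal I_\rho V=\int_0^\infty e^{-\rho|\zeta-\zeta'|}V(\zeta')\,d\zeta'$. Then

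$$
\mathcal I_\rho W^2\le\delta+2\delta^2/\rho,\qquad \rho\,\mathcal I_\rho W^2\le5W,\qquad \delta\rho^2\mathcal I_\rho W\le2(1+\delta\rho)W. \tag{A 1a–c}
$$

For (a), split the integral at $\zeta'=1$. For (b), the range $\zeta'\ge\zeta/2$ gives at most $2W(\zeta/2)^2\le4W(\zeta)$. On the remaining range use $\rho e^{-\rho\zeta/2}\le1/\zeta$ and $\int_0^\zeta W^2\le\zeta W(\zeta)$. For (c), use $W(\zeta')\le W(\zeta)(1+|\zeta-\zeta'|/\delta)$.

If $k=0$ the lemma is immediate, because $|s^2+\lambda^2|\ge n^2/C$ in $\Sigma$. Let $k\ge1$ and $\beta=\beta_r+i\beta_i$. The moduli of $\sin(x+iy)$ and $\cos(x+iy)$ lie between $\sinh|y|$ and $\cosh y$. Hence

$$
\rho_\pm\equiv\pm\operatorname{Re}\mu_\pm=\frac{k\sinh2\beta_i}{2|\sin(\gamma\pm\beta)|^2}\ge k\tanh\beta_i .
$$

We also have

$$
\cos\beta_r\sinh\beta_i=\operatorname{Re}\lambda\ge\delta/C,\qquad \mu_+-\mu_-=-\frac{ik\sin2\beta}{s^2-\omega^2}. \tag{A 2}
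$$

Choose $\lambda_0$ smaller than $s/2$ and smaller than half the least positive value of $sk-1$. We first bound the fields themselves. The symbol $\asymp$ means that the ratio is bounded above and below.

### A.1 Evanescent modes: $|\lambda|>\lambda_0$ or $sk>1$

Here $\omega$ stays a fixed distance from $[-1,1]$, so $\beta_i\ge1/C$. By (3.1), the sines and cosines of $\beta$ and $\gamma\pm\beta$ all have modulus $\asymp n$. Thus $\rho_\pm\asymp|\mu_\pm|\asymp k$ and $|\sin2\beta|\asymp|s^2-\omega^2|\asymp n^2$. From (2.7) and (A 1a,b),

$$
|Y_\pm|\le Ck\,\mathcal I_{k/C}W^2\le C\min(W,k\delta).
$$

Then (2.8) gives

$$
|\eta|+|h|\le Cn^{-2}W,\qquad |h|\le C\delta/n,\qquad |\Pi|\le Cn\delta. \tag{A 3}
$$

### A.2 Propagating harmonics: $|\lambda|\le\lambda_0$ and $2\le k\le1/s$

Now $n$, $\beta$ and $\mu_\pm$ are bounded, and $|s^2-\omega^2|\asymp1$. Let $\rho=\min\rho_\pm$. Since $|\cos\beta|\ge\cos\beta_r$, (A 2) shows that $\rho|\sin2\beta|\ge\delta/C$, and in particular $\rho\ge\delta/C$. By (A 1a), $|Y_\pm|\le C\delta$, so $|\Pi|\le C\delta$.

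The estimate of $h$ needs more care, because $\sin2\beta$ is small if $sk=1$. In $Y_++Y_-$, the range $\zeta'\ge1$ contributes at most $C\delta^2/\rho\le C\delta|\sin2\beta|$. For $\zeta'\le1$ the integrand is

$$
\begin{cases}
e^{-\mu_+\zeta'}(e^{\mu_+\zeta}-e^{\mu_-\zeta})(ikg-\mu_+f),&\zeta<\zeta',\\
e^{\mu_-\zeta}\big[e^{-\mu_-\zeta'}(ikg-\mu_-f)-e^{-\mu_+\zeta'}(ikg-\mu_+f)\big],&\zeta>\zeta'.
\end{cases}
$$

This is at most $C|\mu_+-\mu_-|W^2\le C|\sin2\beta|W^2$ in modulus. Hence $|h|\le C\delta$. Finally $\eta=(f-\Pi-sch)/(s^2-\omega^2)$, and (A 3) follows.

### A.3 Resonant modes: $k=1$ and $|\lambda|\le\lambda_0$

Here $\beta-\gamma=i\lambda/c+O(\lambda^2)$. For small $\lambda_0$ it follows that

$$
|\sin2\beta|\asymp1,\qquad |s^2-\omega^2|\asymp\rho_+\asymp|\lambda|,\qquad |\mu_+|\le C,\qquad \rho_-\asymp|\mu_-|\asymp1/|\lambda|\le C/\delta .
$$

Since $|f|\le CW^2$, (A 1a) gives $|Y_+|\le C\delta$.

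The integrand in $Y_-$ satisfies $|ig-\mu_-f|\le C(W^2+\delta\rho_-W)$. Its integral is at most $C\delta$, by (A 1a) and $W\le1$. It is also at most $CW/\rho_-$, by (A 1b,c). The other term of $Y_-$ obeys the same two bounds, because $\delta\rho_-e^{-\rho_-\zeta}\le CW$.

Thus $|Y_-|\le C\delta$ and $|\mu_-Y_-|\le CW$. Since $|f|/|s^2-\omega^2|\le CW$, equation (2.8) again gives (A 3).

### A.4 Derivatives

The equations give

$$
h_\zeta=-ik\eta,\qquad \Pi_\zeta=ik\big[g-sc\eta-(c^2-\omega^2)h\big],\qquad (s^2-\omega^2)\eta_\zeta=f_\zeta-sch_\zeta-\Pi_\zeta .
$$

By (A 3), $|h_\zeta|\le CW/n$ and $|\Pi_\zeta|\le CnW$. Therefore

$$
\frac\delta n|\eta_\zeta|\le\frac{V+C\delta W}{|s^2-\omega^2|}\le Cn^{-2}W
$$

in all three cases. This proves (3.3).

## Appendix B. Uniqueness for the amplitude equation

Equation (4.5) can be written as $\mathcal A_T+I_1-\varepsilon A=R_0(T)+R_1(\xi,T)$, where

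$$
\begin{aligned}
R_0&=\int_0^\infty(\mathcal A-2\eta_1)\,d\xi,\\
R_1&=-\int_\xi^\infty\big[\mathcal A-2\eta_1+\tfrac i2(\eta^2)_1\big]d\xi'-i\big\langle\{\eta H_\theta+F(m-1)\}e^{-i\theta}\big\rangle .
\end{aligned}
$$

Take two solutions that satisfy (4.7). Let $d$ be their difference, let $\Delta$ denote the difference of any derived quantity, and let $\|d\|$ be the norm in $L^2(0,\infty)$.

For $|\mathcal A|\le\frac12$, the function $\eta$ is smooth in $\theta$, $\operatorname{Re}\mathcal A$ and $\operatorname{Im}\mathcal A$. The difference $\eta-\operatorname{Re}(\mathcal Ae^{i\theta})$ vanishes quadratically at $\mathcal A=0$, together with all its $\theta$-derivatives. Since $\Lambda_k=O(k^2)$, the Fourier series defined by (4.6) converges, and

$$
|H|+|H_\theta|+|K|\le C\vartheta,\qquad |\Delta H|+|\Delta H_\theta|\le C\int_0^\xi|d|\,d\xi',\qquad |\Delta K|\le C\vartheta\|d\| .
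$$

The integrands displayed in $R_0$ and $R_1$ vanish cubically at $\mathcal A=0$. Also $|\eta|+|m-1|\le C\vartheta/(1+\xi)$. Hence

$$
|\Delta R_0|\le C\vartheta\|d\|,\qquad |\Delta R_1|\le C\vartheta\Big\{|d|+\frac{1}{1+\xi}\Big(\|d\|+\int_0^\xi|d|\,d\xi'\Big)\Big\}.
$$

Hardy's inequality, $\|\xi^{-1}\int_0^\xi|d|\,\|\le2\|d\|$, gives $\|\Delta R_1\|\le C\vartheta\|d\|$. For any $X>0$,

$$
\frac12\frac{d}{dT}\int_0^X|d|^2d\xi\le-\tfrac12|\Delta I_1(X)|^2+|\Delta R_0|\,|\Delta I_1(X)|+\|d\|\,\|\Delta R_1\|\le C\vartheta\|d\|^2 .
$$

Integrate from $T=-\infty$ and let $X\to\infty$. Since $\|d\|\le C\vartheta$ and $\vartheta$ is integrable in $T$, Gronwall's inequality gives $d=0$.
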